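\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\def\EE{\mathbb E}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cQ{\mathcal Q}
\def\cU{\mathcal U}
\def\cX{\mathcal X}
\let\epsilon\varepsilon

\title{The hitting time of universality for graphs of bounded maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph is \emph{$\cF_n(d)$-universal} if it contains a copy of every $n$-vertex graph of maximum degree at most $d$. Kim and Lee proved that $G(n,p)$ is $\cF_n(2)$-universal with high probability when $p\geq C(\log n/n)^{1/2}$. The threshold has since been found up to a constant factor for $d=2$, while for $d\geq3$ its exponent has remained open. We determine the hitting time for every fixed $d\geq 2$. With high probability, the random graph process becomes $\cF_n(d)$-universal exactly when every vertex (all but one, if $d+1$ does not divide $n$) lies in a copy of $K_{d+1}$. In particular, the sharp threshold is $(d!\,n^{-d}\log n)^{2/(d(d+1))}$, which proves a conjecture of Ferber, Kronenberg and Luh.
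\end{abstract}

\maketitle

\section{Introduction}

In the random graph $G(n,p)$, the pairs of an $n$-element set $V$ are edges independently with probability $p$. In the \emph{random graph process}, these pairs are added one at a time in a uniformly random order. An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ with $n$.

The last obstacle to the appearance of a given spanning subgraph is often a local one. For perfect matchings it is an isolated vertex~\cite{ER}. For a $K_r$-factor, that is, a partition of the vertex set into $r$-cliques, it is a vertex lying in no $r$-clique. Johansson, Kahn and Vu~\cite{JKV} found the threshold for $K_r$-factors. Building on Kahn's solution of Shamir's problem~\cite{Kahn}, Heckel, Kaufmann, M\"uller and Pasch found the hitting time.

\begin{theorem}[\cite{HKMP}]\label{thm:HKMP}
Let $r\geq 3$ be fixed and let $r$ divide $n$. A.a.s.\ the first graph of the random graph process in which every vertex lies in an $r$-clique has a $K_r$-factor.
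\end{theorem}

Universality asks for many subgraphs at once: a graph is \emph{$\cF$-universal} if it contains a copy of each member of the family $\cF$. For spanning trees and cycle factors in random graphs, see~\cite{Mont,CLZ}. We study the family $\cF_n(d)$ of $n$-vertex graphs of maximum degree at most $d$. Each single member of $\cF_n(d)$ has threshold at most that of a $K_{d+1}$-factor~\cite{FKNP}, but there are far too many members for a direct union bound. The following bound is due to Dellamonica, Kohayakawa, R\"odl and Ruci\'nski for $d\geq3$, and to Kim and Lee for $d=2$.

\begin{theorem}[\cite{DKRR,KL}]
For each $d\geq2$ there is a $C$ such that $G(n,p)$ is a.a.s.\ $\cF_n(d)$-universal whenever $p\geq C(\log n/n)^{1/d}$.
\end{theorem}

Kim and Lee asked for the largest $a(d)$ such that $p\geq n^{-a(d)+o(1)}$ suffices. Ferber, Kronenberg and Luh~\cite{FKL} showed that $p\geq C(\log n/n^2)^{1/3}$ suffices for $d=2$, which is best possible apart from the constant. They conjectured that for every $d$ the threshold is that of a $K_{d+1}$-factor, so that $a(d)=2/(d+1)$. For $d\geq 3$, Ferber and Nenadov~\cite{FN} proved $a(d)\geq 1/(d-1/2)$. Very recently Campos, Morris, Morris and Riordan improved this for $d\geq4$, using a container theorem of Campos and Cheng~\cite{CC}.

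\begin{theorem}[\cite{CMMR}]
For all $d\geq2$ and $\epsilon>0$, the graph $G(n,p)$ is a.a.s.\ $\cF_n(d)$-universal whenever $p\geq n^{-2/(d+2)+\epsilon}$.
\end{theorem}

They also showed that $a(d)=2/(d+1)$ would follow from a conjectured strengthening of the Park--Pham theorem \cite[Conjecture 1.3]{CC}.

We prove the conjecture of Ferber, Kronenberg and Luh, in a hitting time form. Call a vertex \emph{uncovered} if it lies in no copy of $K_{d+1}$. Put $h=0$ if $d+1$ divides $n$, and $h=1$ otherwise.

\begin{theorem}\label{thm:main}
Let $d\geq2$ be fixed. A.a.s.\ the first graph of the random graph process with at most $h$ uncovered vertices is also the first one that is $\cF_n(d)$-universal.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $d\geq2$ be fixed and write $\binom{n-1}{d}p^{\binom{d+1}{2}}=\log n+c_n$. If $c_n\to c\in\mathbb R$, then
\[
\Pr\big[G(n,p)\text{ is $\cF_n(d)$-universal}\big]=(1+he^{-c})\,e^{-e^{-c}}+o(1).
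\]
Hence $G(n,p)$ is a.a.s.\ $\cF_n(d)$-universal if and only if $c_n\to\infty$.
\end{corollary}

In the case $d=2$ of Kim and Lee, the sharp threshold is therefore $(2\log n/n^2)^{1/3}$.

The proof applies to other families too. Call a graph \emph{$\lambda$-sparse} if $e(F)\leq\lambda(v(F)-1)$ for every subgraph $F$ with at least one vertex, that is, if its $1$-density is at most $\lambda$. The next statement was proved in~\cite{CMMR} with the $2$-density in place of the $1$-density, and its authors proposed the $1$-density as the right parameter.

\begin{theorem}\label{thm:density}
Let $d\geq2$, $\lambda\geq1$ and $\epsilon>0$ be fixed. If $p\geq n^{-1/\lambda+\epsilon}$, then a.a.s.\ $G(n,p)$ contains every $\lambda$-sparse member of $\cF_n(d)$.
\end{theorem}

Our embedding scheme is that of~\cite{CMMR}. If a graph is not extremely likely to appear, then its copies have a cheap cover. Such a cover is evaded by placing small pieces of the graph on the heavy vertices and embedding the rest with the local lemma. We add two ingredients. The first, Lemma~\ref{lem:scramble}, intersects many copies of a down-set, permuted by random permutations of the \emph{edges} of $K_n$. It replaces the conjecture of Campos and Cheng, which we neither prove nor assume. The second is a way to combine the embedding with a clique factor when no density can be spared. We show that many sets have a $K_{d+1}$-factor on their complement, and we steer the embedding onto one of them.

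Section~\ref{sec:two} defines flexible graphs and reduces the theorems to two lemmas. These are proved in Sections~\ref{sec:univ} and~\ref{sec:flex}.

\medskip
\noindent\textbf{Notation and convention:} We write $E=\binom V2$ and $N=|E|$. A set $S\subset E$ is also viewed as a graph without isolated vertices, with vertex set $V(S)$. The distribution of the edge set of $G(n,p)$ is $\mu_p$. Logarithms are natural unless a base is shown, and $n$ is large in terms of all constants. We use Harris' inequality: in a product space, two decreasing events are positively correlated, and a decreasing and an increasing event are negatively correlated.

\section{Flexible graphs and two lemmas}\label{sec:two}

Fix an integer $r\geq1$. A set $X\subset V$ is a \emph{remainder} of a graph $G$ on $V$ if $V\setminus X$ can be partitioned into $r$-cliques of $G$. An integer $m$ is \emph{admissible} if $0\leq m\leq n$ and $m\equiv n\pmod r$.

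\begin{definition}
For $\xi>0$, a graph $G$ on $V$ is \emph{$(r,\xi)$-flexible} if it has the following two properties.
\begin{itemize}
\item[(P1)] For every admissible $m\geq\xi^{-2}$, there are at least $n^{-\xi m}\binom nm$ remainders of size $m$.
\item[(P2)] For every admissible $m$ with $1\leq m<2\xi^{-2}$, some vertex lies in at least $\frac12\binom{n-1}{m-1}$ remainders of size $m$. If $r$ divides $n$, then the empty set is a remainder.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:univ}
Fix $d\geq2$, $r\geq1$, $\lambda\geq1$ and $\epsilon>0$, and let $\xi>0$ be a sufficiently small constant. Let $G$ be $(r,\xi)$-flexible and let $\Gamma=G(n,p)$ with $p\geq n^{-1/\lambda+\epsilon}$. Then the following holds with probability $1-o(1)$, uniformly in $G$. For every admissible $m$ and every $\lambda$-sparse $H\in\cF_m(d)$, the graph $\Gamma$ contains a copy of $H$ whose vertex set is a remainder of $G$.
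\end{lemma}

For the second lemma, give the elements of $E$ independent uniform labels in $[0,1]$, and let $G_t$ consist of the pairs with label at most $t$. Let $\tau$ be the least $t$ for which $G_t$ has at most $h$ uncovered vertices.

\begin{lemma}\label{lem:flex}
Fix $r=d+1\geq3$, $\epsilon>0$ and $0<\xi\leq1/(2r+8)$. Let $\Gamma=G(n,n^{-2/r-\epsilon})$ be independent of the labels. Then a.a.s.
\begin{itemize}
\item[(a)] $G_\tau$ is $(r,\xi)$-flexible, and
\item[(b)] for every $t<\tau$, the graph $G_t\cup\Gamma$ has $h+1$ pairwise non-adjacent uncovered vertices.
\end{itemize}
\end{lemma}

When $r=1$ every set is a remainder, so Theorem~\ref{thm:density} is the case $r=1$, $m=n$ of Lemma~\ref{lem:univ}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r=d+1$ and $\lambda=\frac{d(d+2)}{2(d+1)}=\frac r2-\frac1{2r}$. Every $K_r$-free graph of maximum degree at most $d$ is $\lambda$-sparse. Indeed, for a subgraph $F$ with $v\geq2$ vertices, the ratio $e(F)/(v-1)$ is at most $d/2$ if $v\leq d$, at most $r/2-1/d$ if $v=d+1$, and at most $dv/(2v-2)\leq\lambda$ if $v\geq d+2$.

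Define $\epsilon>0$ by $1/\lambda-\epsilon=2/r+\epsilon$, and take $\Gamma$ as in Lemma~\ref{lem:flex}. List the edges of $\Gamma$ in a random order, followed by the other pairs in the order of their labels. By symmetry this is a uniformly random order of $E$. From $\Gamma$ onwards, the graphs of the resulting process are the graphs $G_t\cup\Gamma$. Since $G_\tau$ and $\Gamma$ are independent, a.a.s.\ the conclusions of both lemmas hold, with $G=G_\tau$ and a small $\xi$.

By (b), the first graph of the process with at most $h$ uncovered vertices is $G_\tau\cup\Gamma$. No earlier graph contains the disjoint union of $\lfloor n/r\rfloor$ copies of $K_r$ and a clique on the other $n-r\lfloor n/r\rfloor$ vertices, because every uncovered vertex would have to lie in that last clique.

Now take any member of $\cF_n(d)$. Each of its $r$-cliques is a component, and deleting these components leaves a $\lambda$-sparse graph $H$ of admissible order. Embed $H$ in $\Gamma$ onto a remainder $X$ of $G_\tau$, and embed the deleted cliques in $G_\tau-X$. This shows that $G_\tau\cup\Gamma$ is universal.
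\end{proof}

Corollary~\ref{cor:main} is deduced after Lemma~\ref{lem:poisson}.

\section{Universality from a flexible graph}\label{sec:univ}

In this section we prove Lemma~\ref{lem:univ}. We may assume $\epsilon<1/\lambda$. Set
\[
\gamma=\frac\epsilon{12},\qquad \delta=\frac\gamma4,\qquad \alpha=\frac1\lambda-\gamma,\qquad k=\lceil1/\delta\rceil,
\]
\[
R=\lceil1/\gamma\rceil,\qquad K=Rd^{R+1},\qquad \beta=2^{-K^2}d^{-2K(R+1)-1}.
\]
These constants do not depend on $\xi$. A $\lambda$-sparse graph $J$ with $c(J)$ components satisfies
\begin{equation}\label{eq:sparse}
v(J)-c(J)\geq(\alpha+\gamma)\,e(J).
\end{equation}
We need two standard tools.

\begin{lemma}[Janson's inequalities, {\cite[Theorems 2.14 and 2.18]{JLR}}]\label{lem:janson}
Let $I_i$ be the indicator that $G(n,p)$ contains a set $S_i\subset E$, and let $X=\sum_iI_i$. Let $\Delta$ be the sum of $\EE(I_iI_j)$ over ordered pairs $i\neq j$ with $S_i\cap S_j\neq\emptyset$. Then
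\[
\Pr[X=0]\leq e^{-\EE X+\Delta}\qquad\text{and}\qquad \Pr[X\leq\EE X/2]\leq\exp\Big(-\frac{(\EE X)^2}{8(\EE X+\Delta)}\Big).
\]
\end{lemma}

\begin{lemma}[Local lemma for bijections, \cite{LS}]\label{lem:LLL}
Let $f$ be a uniformly random bijection between two finite sets, and let $A_i$ be the event that $f$ extends a given partial bijection $f_i$. Write $i\sim j$ if $i\neq j$ and the domains or the images of $f_i$ and $f_j$ meet. If there are $x_i\in[0,1)$ with $\Pr[A_i]\leq x_i\prod_{j\sim i}(1-x_j)$ for all $i$, then with positive probability no $A_i$ occurs.
\end{lemma}

\subsection{Covers}

A \emph{down-set} is a family $\cI\subset2^E$ closed under taking subsets. A \emph{cover} for $\cI$ is a family $\cC$ of non-empty subsets of $E$ such that every set \emph{not} in $\cI$ contains a member of $\cC$.

Up to constants, the next lemma is a weak form of a theorem of Campos and Cheng \cite[Theorem~1.2]{CC}. We include a short proof for completeness. Like theirs, it runs the fragmentation argument of Park and Pham~\cite{PP} with conditioned random sets.

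\begin{lemma}\label{lem:cover}
Let $\eta=n^{-2\gamma}$ and $0<p\leq1$. Every down-set $\cI$ with $\mu_p(\cI)\geq e^{-\eta pN/2}$ has a cover with at most $\eta N(\eta^3p)^{1-s}$ members of size $s$, for each $s\geq1$.
\end{lemma}

\begin{proof}
Put $\kappa=1/\log_2(N+1)$, $T=\lceil\kappa^{-1}\log N\rceil$, $z=\eta p/\log^4n$ and $b=2TzN$.

We first prune $\cI$. For a down-set $\cD$ and $W\in\cD$, let $\partial W=\{x\in E: W\cup\{x\}\notin\cD\}$. Start with $\cD=\cI$. While some $W\in\cD$ has $|W|\leq b$ and $|\partial W|>\eta N$, delete $W$ and all its supersets from $\cD$. The deleted sets are disjoint from $\partial W$, so each step removes measure at most $e^{-\eta pN}$. There are at most $(N+1)^b=e^{o(\eta pN)}$ steps. We therefore end with a non-empty down-set $\cD\subset\cI$ in which $|\partial W|\leq\eta N$ for every member $W$ of size at most $b$.

Next we describe one round of fragmentation. Let $\cE$ be a non-empty down-set, and choose $W\in\cE$ with probability $\nu(W)$ proportional to $z^{|W|}$. Each element lies in $W$ with probability at most $z$, so $\EE|W|\leq zN$. Let $\cU(\cE,W)$ consist of the sets $S\notin\cE$ such that
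\[
W\cup S'\in\cE\quad\text{for every $S'\subset S$ with $|S'|<(1-\kappa)|S|$.}
\]
We claim that
\begin{equation}\label{eq:round}
\EE\,\big|\{S\in\cU(\cE,W):|S|=s\}\big|\leq16^sNz^{1-s}.
\end{equation}
To each pair $(W,S)$ with $S\in\cU(\cE,W)$ and $|S|=s$, assign a set $Y\subset S$ of size $\lfloor\kappa s\rfloor+1$, and put $Z=W\cup(S\setminus Y)$. Then $Z\in\cE$ and $\nu(W)\leq z^{1-s}\nu(Z)$. Given $Z$, there are at most $N^{\kappa s+1}\leq2^sN$ choices for $Y$. Fix a pair $(Z,Y)$ that occurs, and fix an $s$-set $S^*\subset Z\cup Y$ that is not in $\cE$. If $(W,S)$ leads to $(Z,Y)$, then $W\cup(S\cap S^*)$ contains $S^*$, and hence $|S\setminus S^*|\leq\kappa s$. This leaves at most $2^s(N+1)^{\kappa s}=4^s$ choices for $S$. Since $W\setminus S=Z\setminus S$, there are then at most $2^s$ choices for $W$. Summing over $Z$ gives~\eqref{eq:round}.

Now let $U_0=\emptyset$. For $i=1,\dots,T$, let $\cE_i=\{A\subset E:A\cup U_{i-1}\in\cD\}$, choose $W_i\in\cE_i$ as above, and put $U_i=U_{i-1}\cup W_i\in\cD$. Let $\cU=\bigcup_i\cU(\cE_i,W_i)$. By Markov's inequality, with probability at least $1-\frac12-\sum_{s\geq1}4^{-s}>0$ we have $|U_T|\leq b$ and, for every $s$, at most $64^sTNz^{1-s}$ sets of size $s$ in $\cU$. Fix such an outcome. Let $\cC$ consist of the singletons from $\partial U_T$ and the members of $\cU$ of size at least $2$. There are at most $\eta N$ singletons, and $64^sTNz^{1-s}\leq\eta N(\eta^3p)^{1-s}$ for $s\geq2$.

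It remains to check that $\cC$ is a cover. Let $A\notin\cI$, and let $a_i$ be the least size of a set $S\subset A$ with $S\cup U_i\notin\cD$. Then $N\geq a_0\geq\dots\geq a_T\geq1$. If $a_T=1$, then $A$ meets $\partial U_T$. Otherwise, as $(1-\kappa)^TN\leq1$, there is an $i$ with $a_i\geq(1-\kappa)a_{i-1}$. A set $S\subset A$ attaining $a_{i-1}$ then lies in $\cU(\cE_i,W_i)$ and has size at least $2$.
\end{proof}

The weight of this cover is on the scale of $pn^2$, the number of edges, and this is why the $2$-density appears in~\cite{CMMR}. We now bring it down to the scale of $n$, at the price of giving matchings a smaller weight. Define
\[
w(S)=\begin{cases}n^{-|S|}&\text{if $S$ is a matching,}\\ n^{-\alpha|S|}&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:scramble}
Let $p=n^{-\alpha+10\gamma}$. Every down-set $\cI$ with $\mu_p(\cI)\geq\exp(-n\log^2n)$ has a cover $\cC$ with
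\begin{equation}\label{eq:cheap}
\sum_{S\in\cC}n^{\gamma|S|}w(S)\leq n^{1-\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta=n^{-2\gamma}$ and $M=\lfloor\eta pN/(2n\log^2n)\rfloor$, so that $n^{1-\alpha+7\gamma}\leq M\leq n$. Take independent uniformly random permutations $\sigma_1,\dots,\sigma_M$ of $E$. Each sends two given elements of $E$ to adjacent edges with probability $4/(n+1)$. The probability that at least $t=\lceil\log n\rceil$ of them do so is at most $4^t/t!=o(N^{-2})$. Hence we can fix the permutations so that, for every $S\subset E$,
\begin{equation}\label{eq:few}
\big|\{j:\sigma_j(S)\text{ is not a matching}\}\big|\leq|S|^2\log n.
\end{equation}

Let $\cI^*=\{A\subset E:\sigma_j(A)\in\cI\text{ for all }j\}$. This is an intersection of $M$ down-sets, each of measure $\mu_p(\cI)$. By Harris' inequality, $\mu_p(\cI^*)\geq\mu_p(\cI)^M\geq e^{-\eta pN/2}$. Lemma~\ref{lem:cover} gives a cover $\cC^*$ for $\cI^*$ in which the number $C_s$ of $s$-sets satisfies
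\[
C_s\leq\tfrac12\,n^{2-2\gamma}\,n^{(\alpha-4\gamma)(s-1)}.
\]
If $A\notin\cI$, then $\sigma_j^{-1}(A)\notin\cI^*$. Thus each of the $M$ families $\sigma_j(\cC^*)$ is a cover for $\cI$.

For every $j$, the matchings in $\sigma_j(\cC^*)$ contribute to the sum in~\eqref{eq:cheap} at most
\[
\sum_{s\geq1}C_sn^{(\gamma-1)s}\leq\tfrac12n^{1-\gamma}\sum_{s\geq1}n^{-3\gamma(s-1)}=\big(\tfrac12+o(1)\big)n^{1-\gamma},
\]
since $\alpha\leq1$. By~\eqref{eq:few}, the contribution of the other members, averaged over $j$, is at most
\[
\frac{\log n}M\sum_{s\geq1}s^2C_sn^{(\gamma-\alpha)s}\leq\frac{\log n}M\,n^{2-\alpha-\gamma}\sum_{s\geq1}s^2n^{-3\gamma(s-1)}=o(n^{1-\gamma}).
\]
So some $\sigma_j(\cC^*)$ satisfies~\eqref{eq:cheap}.
\end{proof}

\subsection{Pieces}

The two lemmas of this subsection are versions of the gadget lemmas in \cite[Section~3]{CMMR}. Let $H\in\cF_m(d)$ be $\lambda$-sparse. A set $P\subset V(H)$ is \emph{closed} if
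\[
|V(F)\setminus P|\geq\alpha\,e(F)\quad\text{for every subgraph $F\subset H$ with no edge inside $P$.}
\]
Single vertices are closed, by~\eqref{eq:sparse}.

\begin{lemma}\label{lem:pieces}
There are at least $\beta m$ disjoint sets $Q_a\subset V(H)$, called \emph{pieces}, each with a root $a\in Q_a$ and with no edges between them, such that the following hold.
\begin{itemize}
\item[(i)] The rooted graphs $H[Q_a]$ are all isomorphic to one connected rooted graph $Q$ with at most $K$ vertices.
\item[(ii)] $Q_a$ contains every vertex within distance $R$ of $a$.
\item[(iii)] Every union of some pieces and the roots of some other pieces is closed.
\end{itemize}
\end{lemma}

\begin{proof}
For each vertex $a$, let $Q_a$ minimize $|U|-\alpha e(H[U])$ over the sets $U$ containing the ball of radius $R$ about $a$. Comparing $Q_a$ with $Q_a\cup V(F)$ shows that $Q_a$ is closed. By~\eqref{eq:sparse}, deleting a component of $H[Q_a]$ that misses $a$ would lower the value, so $H[Q_a]$ is connected. The minimum is at most $d^{R+1}$, and by~\eqref{eq:sparse} it is at least $\gamma|Q_a|$. Hence $|Q_a|\leq K$.

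Greedily choose at least $md^{-2K(R+1)-1}$ vertices $a$ at pairwise distance more than $2K(R+1)$, and keep those whose rooted graph $H[Q_a]$ has the most frequent isomorphism type. At least $\beta m$ remain, and their pieces are at pairwise distance more than $2KR$.

Let $P$ be as in (iii). To check that $P$ is closed we may assume that $F$ is connected. If $F$ meets at most one of the closed sets that make up $P$, the inequality follows from the closedness of that set or from~\eqref{eq:sparse}. If $F$ meets $b\geq2$ of them, then it contains $b$ disjoint paths of length $KR$, one starting in each. Thus $bK\leq e(F)/R\leq\gamma e(F)$, and $|V(F)\setminus P|\geq v(F)-bK\geq\alpha e(F)$ by~\eqref{eq:sparse}.
\end{proof}

Fix a partition $V=V_1\cup\dots\cup V_k$ into parts whose sizes differ by at most one. A vertex of a rooted graph is \emph{far} if its distance from the root is at least $R$.

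\begin{lemma}\label{lem:extend}
Let $Q$ be a fixed connected $\lambda$-sparse rooted graph. A.a.s.\ $G(n,n^{-\alpha})$ has the following property. Let $i\leq k$, $\emptyset\neq A\subset Y\subset V$ and $B\subset V$, with $|Y|\leq n^\delta|A|$ and $|Y|,|B|\leq n^{1-\delta}$. Then there is a copy of $Q$ with its root in $A$, its other vertices in $V_i\setminus Y$, and no far vertex in $B$.
\end{lemma}

\begin{proof}
We may assume that $Q$ has an edge. Let $o$ be its root, $q=n^{-\alpha}$ and $\mu=n^{v(Q)-1}q^{e(Q)}$. By~\eqref{eq:sparse}, every subgraph $J\subset Q$ satisfies
\begin{equation}\label{eq:ext}
n^{v(Q)-v(J)}q^{e(Q)-e(J)}\leq\mu\,n^{1-c(J)-\gamma e(J)}.
\end{equation}

Given $i$, $A$ and $Y$, let $X$ count the embeddings of $Q$ with the root in $A$ and the other vertices in $V_i\setminus Y$. Then $\EE X=\Theta(|A|\mu)$. Classifying overlapping pairs by their intersection $J$, we get $\EE X+\Delta=O(\mu n^{-\gamma}\EE X)$ from~\eqref{eq:ext}. So Lemma~\ref{lem:janson} gives $\Pr[X\leq\EE X/2]\leq\exp(-\Omega(|A|n^\gamma))$. There are at most $(n+1)^{2an^\delta}$ pairs $(A,Y)$ with $|A|=a$. Hence a.a.s.\ $X=\Omega(|A|\mu)$ for all choices of $i$, $A$ and $Y$.

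For a far vertex $y$ and $u,v\in V$, let $X'$ count the embeddings with $o\mapsto u$ and $y\mapsto v$. If $J$ contains $o$ and $y$, then $c(J)\geq2$ or $e(J)\geq R$, so the right side of~\eqref{eq:ext} is at most $\mu/n$. For fixed $t$, expand $(X')^t$ as a sum over $t$-tuples of embeddings. Classify each embedding by the subgraph $J$ induced on the vertices that it sends to $u$, to $v$, or into the image of an earlier embedding. This gives $\EE(X')^t=O((\mu/n)^t)$. By Markov's inequality with $t>6/\delta$, a.a.s.\ $X'\leq n^{\delta/2-1}\mu$ for all $y$, $u$ and $v$. Consequently only $O(|A||B|n^{\delta/2-1}\mu)=o(|A|\mu)$ of the embeddings counted by $X$ have a far vertex in $B$.
\end{proof}

\subsection{Embedding onto a remainder}

\begin{lemma}\label{lem:evade}
Let $\xi$ be sufficiently small and let $G$ satisfy \textup{(P1)}. Let $\Gamma_1$ have the property in Lemma~\ref{lem:extend} for every connected $\lambda$-sparse rooted graph with at most $K$ vertices. Let $m\geq2\xi^{-2}$ be admissible, let $H\in\cF_m(d)$ be $\lambda$-sparse, and let $\cC$ be a family of non-empty subsets of $E$ satisfying~\eqref{eq:cheap}. Then there is a bijection $f$ from $V(H)$ onto a remainder of $G$ such that $f(E(H))\setminus E(\Gamma_1)$ contains no member of $\cC$.
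\end{lemma}

\begin{proof}
Take the pieces of $H$ and the rooted graph $Q$ from Lemma~\ref{lem:pieces}. Sums over $S$ range over $\cC$.

\medskip
\noindent\textbf{Step 1: a smaller remainder.}
Let $m_0=m-r\lfloor\beta m/(4r)\rfloor$. This is admissible and at least $\xi^{-2}$. As $\xi$ is small, $\beta m/8\leq m-m_0\leq\beta m/4$. Let $\cX$ be the family of remainders of size $m_0$, and let $\cX(C)$ consist of those containing $C$. We pass to a spread subfamily in the usual way (see~\cite{ALWZ}). Put $\rho=n^{\delta-1}m$, and let $C$ be a maximal set with $|\cX(C)|\geq\rho^{|C|}|\cX|$. By (P1),
\[
|\cX(C)|\leq(m/n)^{|C|}\binom n{m_0}\leq(m/n)^{|C|}n^{\xi m}|\cX|,
\]
so $|C|\leq\xi m/\delta$. Choose $X_0\in\cX(C)$ uniformly at random and put $X_1=X_0\setminus C$. By the maximality of $C$, we have $\Pr[A\subset X_1]\leq\rho^{|A|}$ for every $A\subset V$. Therefore
\[
\EE\,(n/m)^{|V(S)\cap X_1|}\leq\sum_{A\subset V(S)}(\rho n/m)^{|A|}\leq(1+n^\delta)^{2|S|}.
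\]
Let $\omega(S)=n^{\delta|S|}w(S)(n/m)^{|V(S)\cap X_1|}$. Since $\gamma=4\delta$, it follows from~\eqref{eq:cheap} that we can fix $X_0$ with
\begin{equation}\label{eq:total}
\sum_S|V(S)|\,\omega(S)\leq n^{1-\gamma}.
\end{equation}
For $u\in V(S)$, put $\omega_u(S)=(m/n)\omega(S)$ if $u\in X_1$, and $\omega_u(S)=\omega(S)$ otherwise. Define the load of a vertex and the set of heavy vertices by
\[
\ell(u)=\sum_{S:\,u\in V(S)}\omega_u(S),\qquad B=\{u\in V:\ell(u)>1\}.
\]
By~\eqref{eq:total}, $|B|\leq n^{1-\gamma}$ and $|B\cap X_1|\leq mn^{-\gamma}$.

\medskip
\noindent\textbf{Step 2: covering the heavy vertices.}
Fix a $K_r$-factor of $G-X_0$. Its cliques and the single vertices of $X_0$ will be called \emph{blocks}. Every union of blocks that contains $X_0$ is a remainder. Write $\overline A$ for the union of the blocks meeting a set $A$.

Let $B_1=B$. For $i=1,\dots,k$, take a maximal family $\cQ_i$ of disjoint copies of $Q$ in $\Gamma_1$, each with its root in $B_i$, its other vertices in $V_i\setminus\overline{B_i}$, and no far vertex in $B$. Let $B_{i+1}$ consist of the vertices of $B_i$ that are not roots in $\cQ_i$. The union $Y$ of $\overline{B_i}$ and the copies in $\cQ_i$ has at most $(r+K)|B_i|\leq n^{1-\delta}$ vertices. If $|B_{i+1}|>n^{-\delta}|Y|$, then Lemma~\ref{lem:extend} with $A=B_{i+1}$ contradicts maximality. Thus $|B_{i+1}|\leq(r+K)n^{-\delta}|B_i|$, and $B_{k+1}=\emptyset$.

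We now grow a remainder $X$. Start with $X=X_0$ if $m<n/2$, and with $X=X_0\cup\overline B$ otherwise. In both cases
\[
|X\cap B|\leq(\xi/\delta+2n^{-\gamma})m\qquad\text{and}\qquad|X\setminus X_0|\leq2rmn^{-\gamma}.
\]
For $i=k,k-1,\dots,1$, \emph{select} every copy in $\cQ_i$ whose root lies in $X$ but in no previously selected copy. Then add to $X$ all blocks meeting the newly selected copies.

The selected copies are disjoint. Indeed, the non-root vertices at stage $i$ lie in $V_i\setminus B_i$, whereas a copy from a stage $j>i$ lies in $V_j\cup B_j$, and $B_j\subset B_i$. The blocks added at stage $i$ miss $B_i$, and every vertex of $B_i\setminus B_{i+1}$ is a root in $\cQ_i$. By induction, after stage $i$ the selected copies contain $X\cap B_i$.

Each stage multiplies $|X\cap B|$ by at most $1+rK$. As $\xi$ is small, the number of selected copies is therefore at most
\[
(1+rK)^k(\xi/\delta+2n^{-\gamma})m\leq\frac{\beta m}{16rK},
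\]
and at the end $|X\setminus X_0|\leq\beta m/8\leq m-m_0$. Add further blocks that miss $B$ until $|X|=m$. There are enough of them: if $m<n/2$ because $|\overline B|=o(n)$, and otherwise because $\overline B\subset X$. Now $X$ is a remainder of size $m$, and every vertex of $X\cap B$ is a non-far vertex of a selected copy.

\medskip
\noindent\textbf{Step 3: a partial embedding.}
Let $Z_0$ be the union of $X\setminus X_1$ and the selected copies. Then $|Z_0|\leq m-m_0+|C|+\beta m/16\leq\beta m/2$. Put
\[
g(v,u)=\sum_{S:\,u,v\in V(S)}\frac{\omega_v(S)}{|V(S)|},\qquad\text{so that}\qquad\sum_{u\in V}g(v,u)=\ell(v).
\]
Start with $Z=Z_0$. While some $u\in X\setminus Z$ has $\sum_{v\in Z\setminus B}g(v,u)>2$, add $u$ to $Z$. If $t$ vertices are added, then the final set satisfies $2t\leq\sum_{v\in Z\setminus B}\ell(v)\leq|Z_0|+t$. Hence $|Z|\leq\beta m$, and
\begin{equation}\label{eq:free}
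u\in X_1\setminus B\quad\text{and}\quad\sum_{v\in Z\setminus B}g(v,u)\leq2\qquad\text{for all $u\in X\setminus Z$.}
\end{equation}

Map distinct pieces of $H$ onto the selected copies, preserving roots. Map the roots of distinct further pieces to the other vertices of $Z$. This gives a bijection $\psi\colon P\to Z$ from a closed set $P\subset V(H)$, and $\psi$ sends the edges of $H[P]$ to edges of $\Gamma_1$. By Lemma~\ref{lem:pieces}(ii), if $\psi(a)\in B$ then all neighbours of $a$ lie in $P$.

\medskip
\noindent\textbf{Step 4: the random extension.}
Extend $\psi$ to $f\colon V(H)\to X$ by a uniformly random bijection from $V(H)\setminus P$ to $X\setminus Z$. These sets have $m'\geq m/2$ elements. A \emph{placement} of a set $S\in\cC$ with $V(S)\subset X$ is an injection $\pi\colon V(S)\to V(H)$ that agrees with $\psi^{-1}$ on $V(S)\cap Z$, sends the other vertices outside $P$, and sends each edge of $S$ to an edge of $H$ not inside $P$. Let $A_\pi$ be the event that $f^{-1}$ extends $\pi$. It suffices to avoid all these events.

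Consider only sets $S$ that have a placement. They satisfy $V(S)\cap B=\emptyset$, by the last sentence of Step~3. Let $s=|S|$ and $t=|V(S)\setminus Z|$, so that $1\leq t\leq2s$, and let $b$ be the number of components of $S$ that miss $Z$. Applying~\eqref{eq:sparse} to these components and the closedness of $P$ to the others, we get $t-b\geq\alpha s$. If $S$ is a matching, then $t-b=s$. In either case
\begin{equation}\label{eq:key}
n^{b-t}\leq w(S).
\end{equation}

We have $\Pr[A_\pi]=(m'-t)!/m'!\leq(e/m')^t\leq(6/m)^t$. Put $x_\pi=(24/m)^t$. Embedding a spanning forest shows that $S$ has at most $m^bd^s$ placements. By~\eqref{eq:key}, the sum of $x_\pi$ over them is at most
\[
y(S):=m^bd^s(24/m)^t\leq(576d)^s(m/n)^b(n/m)^tw(S).
\]
Since $V(S)\setminus Z\subset X_1$, this gives
\begin{align}
y(S)&\leq n^{-\delta s/2}(m/n)\,\omega(S)&&\text{if $b\geq1$,}\label{eq:y1}\\
y(S)&\leq n^{-\delta s/2}\,\omega_v(S)&&\text{for every $v\in V(S)\cap Z$.}\label{eq:y2}
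\end{align}

We claim that, for each vertex of $X\setminus Z$ or of $V(H)\setminus P$, the sum of $x_\pi$ over all placements involving that vertex is $o(1)$.

First let $u\in X\setminus Z$. By~\eqref{eq:free} and~\eqref{eq:y1}, the sets with $b\geq1$ contribute at most $n^{-\delta/2}\ell(u)\leq n^{-\delta/2}$. Every other set has a vertex in $Z\setminus B$, and $|V(S)|n^{-\delta s/2}\leq2n^{-\delta/2}$. So by~\eqref{eq:free} and~\eqref{eq:y2}, these sets contribute at most
\[
2n^{-\delta/2}\sum_{v\in Z\setminus B}g(v,u)\leq4n^{-\delta/2}.
\]

Next let $a\in V(H)\setminus P$. If $u$ lies in a component of $S$ missing $Z$, then at most $m^{b-1}d^s$ placements of $S$ have $\pi(u)=a$. By~\eqref{eq:total} and~\eqref{eq:y1}, all placements of this kind contribute at most
\[
\sum_{S:\,b\geq1}|V(S)|\,y(S)/m\leq n^{-\gamma}.
\]
For any other placement involving $a$, the set $S$ has a vertex $v\in Z\setminus B$ such that $\psi^{-1}(v)$ is within distance $s$ of $a$. For each $s$ there are at most $d^{s+1}$ such vertices $v$, and each has $\ell(v)\leq1$. By~\eqref{eq:y2}, these placements contribute at most $\sum_{s\geq1}d^{s+1}n^{-\delta s/2}=o(1)$. This proves the claim.

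In particular, each of these sums is at most $1/2$. A placement $\pi$ involves $2t$ such vertices, so
\[
x_\pi\prod_{\pi'\sim\pi}(1-x_{\pi'})\geq4^{-t}x_\pi\geq\Pr[A_\pi].
\]
Lemma~\ref{lem:LLL} now provides $f$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:univ}]
First consider $m\geq2\xi^{-2}$. We may assume that $\Gamma$ contains the union of independent graphs $\Gamma_1=G(n,n^{-\alpha})$ and $\Gamma_2=G(n,n^{-\alpha+10\gamma})$. A.a.s.\ $\Gamma_1$ satisfies the hypothesis of Lemma~\ref{lem:evade}, and we fix such a $\Gamma_1$. Given $H$, let $\cI$ be the down-set of all $A\subset E$ such that $\Gamma_1\cup A$ has no copy of $H$ whose vertex set is a remainder of $G$. The set $f(E(H))\setminus E(\Gamma_1)$ in Lemma~\ref{lem:evade} is not in $\cI$, so $\cI$ has no cover satisfying~\eqref{eq:cheap}. By Lemma~\ref{lem:scramble},
\[
\Pr[E(\Gamma_2)\in\cI]<\exp(-n\log^2n).
\]
There are only $\exp(O(n\log n))$ choices of $m$ and $H$, so a union bound finishes this case.

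Boundedly many graphs $H$ remain, and the case $m=0$ is part of (P2). Fix $H$ with $1\leq m<2\xi^{-2}$, and let $x$ be the vertex given by (P2). A.a.s.\ $G(n,n^{-\alpha})$ has a copy of $H$ through $x$: embed the components one at a time by Lemma~\ref{lem:extend}, with $A$ a single unused vertex, starting with $x$. Choose one of the copies through $x$ uniformly at random. By symmetry, its vertex set is uniform among the $m$-sets containing $x$. So $G(n,n^{-\alpha})$ has a copy of $H$ on a remainder with probability at least $1/2-o(1)$. Since $\Gamma$ can be coupled to contain $\lceil\log n\rceil$ independent graphs of this kind, it a.a.s.\ has such a copy.
\end{proof}

\section{The stopped random graph is flexible}\label{sec:flex}

In this section we prove Lemma~\ref{lem:flex}. Here $r=d+1$, a \emph{clique} is a copy of $K_r$, and $D(p)=\binom{n-1}{r-1}p^{\binom r2}$. Suppose that $D(p)=\Theta(\log n)$ and that a given clique is present in $G(n,p)$. The expected number of other cliques sharing an edge with it is then
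\begin{equation}\label{eq:overlap}
O\Big(\sum_{i=2}^{r-1}n^{r-i}p^{\binom r2-\binom i2}\Big)=\sum_{i=2}^{r-1}n^{-(i-1)(r-i)/r+o(1)}\leq n^{-1/r+o(1)}.
\end{equation}
The following estimate is standard; compare \cite[Theorem 3.22]{JLR}.

\begin{lemma}\label{lem:poisson}
Let $D(p)=\log n+O(1)$ and $n'=n+O(1)$, and take a fixed number $j$ of vertices of $G(n',p)$. The probability that no clique contains any of them, and the probability that no clique contains exactly one of them, are both $(1+o(1))e^{-jD(p)}$.
\end{lemma}

\begin{proof}
In both cases the expected number of forbidden cliques is $jD(p)+o(1)$, and $\Delta=o(1)$ by~\eqref{eq:overlap}. Harris' inequality gives the lower bound, and Lemma~\ref{lem:janson} gives the upper bound.
\end{proof}

By the method of moments, if $D(p)-\log n\to c$ then the number of uncovered vertices converges to a Poisson variable with mean $e^{-c}$. Since $G(n,p)$ is the random graph process at an independent binomial time, Corollary~\ref{cor:main} follows from Theorem~\ref{thm:main} and monotonicity.

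For a constant $L>0$, define $p_\pm$ by $D(p_\pm)=\log n\pm L$. By the Poisson limit, the event
\begin{equation}\label{eq:window}
p_-<\tau\leq p_+
\end{equation}
has probability as close to $1$ as we wish when $L$ and then $n$ are large. So we may fix $L$ and prove that a.a.s.\ \eqref{eq:window} implies the conclusions of Lemma~\ref{lem:flex}. All statements about $\tau$ below are meant in this sense.

\subsection{The last uncovered vertices}

Let $U$ be the set of uncovered vertices of $G_{p_-}$, and let $G^+=G_{p_+}\cup\Gamma$.

\begin{lemma}\label{lem:last}
Let $Y\subset V$ be a given set of bounded size. A.a.s.\ the following hold in $G^+$.
\begin{itemize}
\item[(i)] No clique meeting $U$ uses an edge of $\Gamma$ or shares an edge with another clique.
\item[(ii)] No two vertices of $U$ are adjacent.
\item[(iii)] $U\cap Y=\emptyset$, and no uncovered vertex of $G_{p_-}-Y$ has a neighbour in $Y$.
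\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:poisson}, a given vertex is uncovered in $G_{p_-}$, or in $G_{p_-}-Y$, with probability $O(1/n)$. Two given vertices both lie in $U$ with probability $O(1/n^2)$. These events are decreasing, in the sense that they are preserved when labels are raised or edges of $\Gamma$ are removed.

In $G^+$, a given vertex lies in a clique using an edge of $\Gamma$ with probability $O(n^{-\epsilon}\log n)$. By~\eqref{eq:overlap}, it lies in a clique sharing an edge with another clique with probability $o(1)$. It has a neighbour in a given bounded set with probability $o(1)$. These events are increasing. Harris' inequality and a union bound over vertices and pairs complete the proof.
\end{proof}

For $p_-\leq t<\tau$, the graph $G_t$ has at least $h+1$ uncovered vertices, all in $U$. By (i) they remain uncovered in $G_t\cup\Gamma$, and by (ii) they are pairwise non-adjacent there. The same vertices serve for smaller $t$. This proves Lemma~\ref{lem:flex}(b).

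By (i) and (ii), no single edge arriving by time $p_+$ completes cliques at two vertices of $U$. Hence the set $Z$ of uncovered vertices of $G_\tau$ a.a.s.\ has exactly $h$ elements.

\subsection{Property (P2)}

\begin{lemma}\label{lem:P2}
Let $m$ be admissible and bounded, and let $Y$ be a given set of $m-h$ vertices. Then a.a.s.\ $Y\cup Z$ is a remainder of $G_\tau$ of size $m$.
\end{lemma}

\begin{proof}
Assume the conclusions of Lemma~\ref{lem:last}. Then $|Y\cup Z|=m$. Every vertex $v\notin Y\cup Z$ lies in a clique of $G_\tau$, and no such clique meets $Z$. If all cliques at $v$ met $Y$, then $v$ would violate (iii). So $G_\tau-(Y\cup Z)$ has no uncovered vertex.

For an $m$-set $X$, let $\cB_X$ be the event that, for some $t$, the graph $G_t-X$ has neither an uncovered vertex nor a $K_r$-factor. It remains to exclude $\cB_{Y\cup Z}$. For a given $X$ we have $\Pr[\cB_X]=o(1)$ by Theorem~\ref{thm:HKMP}, which settles the case $h=0$.

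If $h=1$, then the vertex in $Z$ is uncovered in $G_{p_-}-Y$. For $x\notin Y$, let $\varphi_x$ be the conditional probability that $x$ is uncovered in $G_{p_-}-Y$, given the labels of the pairs in $V\setminus(Y\cup\{x\})$. These labels determine $\cB_{Y\cup\{x\}}$. Adding a second, independent copy of the vertex $x$ and applying the second estimate in Lemma~\ref{lem:poisson}, we get $\EE\varphi_x^2=O(n^{-2})$. By the Cauchy--Schwarz inequality, the probability that some $x$ is uncovered in $G_{p_-}-Y$ while $\cB_{Y\cup\{x\}}$ holds is at most
\[
\sum_{x\notin Y}\big(\EE\varphi_x^2\cdot\Pr[\cB_{Y\cup\{x\}}]\big)^{1/2}=o(1).\qedhere
\]
\end{proof}

By Markov's inequality, a.a.s.\ for each admissible $m<2\xi^{-2}$ at least half of the $(m-h)$-sets $Y$ satisfy the conclusion of Lemma~\ref{lem:P2}. If $h=1$, the vertex in $Z$ is as required in (P2). If $h=0$, a suitable vertex exists by averaging, and the case $m=0$ gives a $K_r$-factor. So $G_\tau$ a.a.s.\ satisfies (P2). In particular, it has $\lfloor n/r\rfloor$ disjoint cliques.

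\subsection{Property (P1)}

Theorem~\ref{thm:HKMP} gives no rate of convergence, so we cannot apply it to all sizes $m$ at once. Instead we show by double counting that one large packing of cliques almost always brings many remainders with it. Comparing the cliques that are present with arbitrary $r$-sets is in the spirit of~\cite{JKV,Kahn}.

\begin{lemma}\label{lem:P1}
Let $M\leq2p_+N$, and let $m\geq\xi^{-2}$ be admissible. Call a graph on $V$ \emph{poor} if it has $\lfloor n/r\rfloor$ disjoint cliques but fewer than $n^{-\xi m}\binom nm$ remainders of size $m$. Then the proportion of poor graphs among those with $M$ edges is at most $n^{-4}$.
\end{lemma}

\begin{proof}
Write $n=ar+s$ and $m=jr+s$ with $0\leq s<r$, and put $y=j\binom r2$. Let $\theta$ be the proportion in question, and assume $\theta>0$. Fix $a$ disjoint cliques in each poor graph $G$ with $M$ edges, and consider the pairs $(G,\cJ)$ where $\cJ$ consists of $j$ of these cliques. There are $\theta\binom NM\binom aj$ such pairs.

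Delete the edges of the cliques in $\cJ$ to obtain $G^-$, and let $X$ be the complement of the other $a-j$ cliques. Then $X$ is a remainder of $G^-$ of size $m$. Every remainder of $G^-$ is also one of $G$. So, given $G^-$, there are fewer than $n^{-\xi m}\binom nm$ possibilities for $X$. Given $X$, there are at most $m!/j!$ possibilities for $\cJ$, and $G^-$ and $\cJ$ determine $G$. Therefore
\[
\theta\binom NM\binom aj\leq\binom N{M-y}\,n^{-\xi m}\binom nm\frac{m!}{j!}.
\]
We have $\binom N{M-y}\leq(3p_+)^y\binom NM$ and $\binom ajj!\geq(a/e)^j\geq(n/(3r))^j$. Since $n^{r-1}p_+^{\binom r2}=O(\log n)$, it follows that
\[
\theta\leq n^{s-\xi m}\Big(3r\,n^{r-1}(3p_+)^{\binom r2}\Big)^j\leq n^{r-\xi m}(\log n)^{2m}\leq n^{r-\xi m/2}.
\]
Finally, $\xi m/2\geq1/(2\xi)\geq r+4$.
\end{proof}

The $M$ pairs with the smallest labels form a uniformly random graph with $M$ edges. By a union bound over $M$ and $m$, a.a.s.\ no $G_t$ with at most $2p_+N$ edges is poor for any admissible $m\geq\xi^{-2}$. A.a.s.\ $G_{p_+}$, and hence $G_\tau$, has at most $2p_+N$ edges. As $G_\tau$ has $\lfloor n/r\rfloor$ disjoint cliques, it satisfies (P1). This completes the proof of Lemma~\ref{lem:flex}.

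\section{Concluding remarks}

Corollary~\ref{cor:main} gives $a(d)=2/(d+1)$ for every $d\geq2$, which answers the question of Kim and Lee.

Lemma~\ref{lem:scramble} relies on the fact that matchings are especially unlikely to lie in a random copy of $H$, and it does not settle the general conjecture of Campos and Cheng. It also loses a small power of $n$. This loss is harmless in Theorem~\ref{thm:main}, because of the gap between the $1$-density of $K_{d+1}$ and that of the other connected graphs of maximum degree at most $d$. It remains visible in Theorem~\ref{thm:density}.

\begin{problem}
Can the factor $n^\epsilon$ in Theorem~\ref{thm:density} be replaced by a power of $\log n$, for all $d$ and $\lambda$?
\end{problem}

For $\lambda=1$ the answer is yes, by Montgomery's theorem on spanning trees~\cite{Mont}.

\end{document}
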